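# The sharp gradient bound for free boundary graphs, and its extension to diffuse interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Silva and Jerison proved an interior gradient bound for monotone one-phase free boundaries that are energy minimizing or bound an NTA domain. Their constant depends on the height in an unspecified way. We prove the bound for all monotone viscosity solutions, with a constant exponential in the height, and we show that this growth is optimal even for minimizers. The same proof gives the Bombieri–De Giorgi–Miranda estimate for level sets of monotone solutions of Allen–Cahn and combustion equations, in every dimension and uniformly in the thickness of the interface.

## 1. Introduction

Let $n\ge2$ and write $x=(x',x_n)$. Balls in $\mathbb R^n$ and $\mathbb R^{n-1}$ are denoted $B_r$ and $B'_r$. The one-phase problem is
$$
u\ge0,\qquad \Delta u=0\ \text{ in }\{u>0\},\qquad |\nabla u|=1\ \text{ on }F(u):=\partial\{u>0\},
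$$
where the boundary is taken relative to the domain. Its energy is $J(u)=\int|\nabla u|^2+\mathbf 1_{\{u>0\}}$.

A *viscosity solution* is a continuous $u\ge0$, harmonic where positive, with the following property. If $\psi$ is smooth, $\psi(x_0)=0$, $\nabla\psi(x_0)\neq0$, and $\psi^+$ touches $u$ from below (above) at $x_0\in F(u)$, then $|\nabla\psi(x_0)|\le1$ (respectively $\ge1$). This class contains the minimizers of $J$ and the viscosity solutions of [DJ].

We consider solutions in $B'_1\times(-L,L)$ such that, for some $\delta>0$,
$$
u\text{ is nondecreasing in }x_n,\qquad \emptyset\ne F(u)\subset\{|x_n|\le L-\delta\}. \tag{1}
$$

### Known results

Building on [D], De Silva and Jerison [DJ, Theorem 1.1] proved the following. If $u$ minimizes $J$ and satisfies (1), then $F(u)$ is the graph of a smooth function $\varphi$, and $\sup_{B'_{1/2}}|\nabla\varphi|\le C(n,L,\delta)$. Their Theorem 1.3 replaces minimality by two hypotheses: $F(u)$ is a continuous graph, and the positive phase is NTA. The constant then also depends on the NTA constants.

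Engelstein, Fernández-Real and Yu [EFY] later showed that monotone viscosity solutions whose free boundary is a continuous graph are locally minimizing, so [DJ] applies to them too. Edelen, Spolaor and Velichkov [ESV] proved Sobolev and Harnack inequalities in the positive phase of a minimizer, and a strong maximum principle.

For minimal graphs, the gradient estimate of Bombieri, De Giorgi and Miranda [BDM] is exponential in the height. To my knowledge, the corresponding rate for free boundaries has not been determined.

De Silva and Jerison also expressed the hope of treating "classes of semilinear problems that include both free boundary problems and minimal surface problems as singular limits"; see also [J]. For the Allen–Cahn equation, level sets are known to be regular under flatness hypotheses: see [Sa, W], and [LLW] for stable solutions with $n\le10$. Applying such results by compactness requires the interface thickness to lie below an uncontrolled threshold depending on the height.

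### New results

**Theorem 1.** *Let $u$ be a viscosity solution in $B_1'\times(-L,L)$ satisfying (1). Then $F(u)$ is the graph of a smooth function $\varphi$ on $B'_1$. For $x'\in B_1'$ and $0<r\le\min\{1-|x'|,\,L-\varphi(x')\}$,*
$$
|\nabla\varphi(x')|\le\exp\Big(C_n+C_n\,\frac{\varphi(x')-\inf_{B'_r(x')}\varphi}{r}\Big), \tag{2}
$$
*where $C_n$ depends only on $n$. In particular, if $\delta\le1/2$, then $\sup_{B'_{1/2}}|\nabla\varphi|\le e^{3C_nL/\delta}$.*

We assume neither minimality, nor the NTA property, nor that $F(u)$ is a graph. The dependence on $L$ is optimal.

**Theorem 2.** *There is an absolute constant $c>0$ with the following property. For all $n\ge2$ and $L\ge2/c$, some minimizer of $J$ in $B'_1\times(-L,L)$ satisfies (1) with $\delta=1$ and has $|\nabla\varphi(0)|\ge e^{cL}$.*

For the equation $\Delta u=f(u)$ we consider two classes of smooth nonlinearities.

* **(A) Double well.** The zeros of $f$ in $[0,1]$ are exactly $0<a<1$, with $f'(0)>0$, $f'(a)<0$, $f'(1)>0$, and $\int_0^1f=0$. Solutions satisfy $0<u<1$.
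* **(B) Combustion.** Here $f(0)=0<f'(0)$, $f>0$ on $(0,1)$, and $f=0$ on $[1,\infty)$. For some $a\in(0,1)$ we have $f'(a)<0$ and $f'\le0$ on $[a,1]$. Solutions satisfy $u>0$.

The singular limits of (A) are minimal surfaces. Those of (B) are one-phase free boundaries.

**Theorem 3.** *Let $f$ be of type (A) or (B), and let $\lambda\in(0,1)$. There is $C=C(n,f,\lambda)$ with the following property. Let $r\ge C$ and $h\ge0$, and suppose that*
$$
\Delta u=f(u),\quad \partial_nu>0\quad\text{in }B'_r\times(-h-r,r),\qquad u(0)=\lambda,\qquad u\le a\ \text{ on }B'_r\times\{-h\}.
$$
*Then*
$$
\frac{|\nabla u(0)|}{\partial_nu(0)}\le e^{C(1+h/r)} .
$$

For example, let $\varepsilon^2\Delta u=f(u)$ and $\partial_nu>0$ in $B'_1\times(-L,L)$. Suppose that $\lambda\le a$, $\delta\le 1/2$, and $\{u=\lambda\}$ is the graph of a function $\varphi$ on $B_1'$ with $|\varphi|\le L-\delta$. Rescaling Theorem 3 gives
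$$
\sup_{B'_{1/2}}|\nabla\varphi|\le e^{3CL/\delta}\qquad\text{whenever }\varepsilon\le\delta/C .
$$
The threshold for $\varepsilon$ does not depend on $L$. In case (A), levels $\lambda>a$ are handled by passing to $1-u(x',-x_n)$. We claim optimality only for the dependence on $L$ in Theorem 1.

### Method

We adapt the integral method of [BDM] and Trudinger [T], rather than the deformation argument of [DJ]. We construct a subsolution $G$ of the linearized equation whose square is comparable to the energy density. The measure $G^2dx$ then plays the role of area, and $\log(G/\partial_nu)$ that of $\log\sqrt{1+|\nabla\varphi|^2}$.

In case (A), the Michael–Simon inequality is replaced by Serre's inequality [Se, Theorem 2.3]. It states that every compactly supported Lipschitz field $S$ of positive semidefinite symmetric matrices on $\mathbb R^n$ satisfies
$$
\int(\det S)^{\frac1{n-1}}\le C_n\Big(\int|\operatorname{div}S|\Big)^{\frac n{n-1}}. \tag{3}
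$$

Section 2 proves the a priori estimate. Section 3 shows that the solutions in Theorem 1 are classical, using [DJ] only for qualitative smoothness. Section 4 proves Theorem 2.

## 2. The a priori estimate

Put $R=r/8$ and $Q_j=B'_{jR}\times(-h-jR,jR)$. We treat three cases together. Cases (A) and (B) are those of Theorem 3, with $\Omega=Q_8$. The third is:

* **(C)** $u$ is a one-phase solution in $Q_8$ with $\Omega:=\{u>0\}=Q_8\cap\{x_n>\varphi(x')\}$. Here $\varphi$ is smooth, $\varphi(0)=0$, $\varphi\ge-h$, and $\partial_nu>0$ in $\Omega$. We set $f=0$.

In case (C), $u$ is smooth up to $F(u)$, and $\nabla u$ is the upward unit normal there. Hence $\partial_nu>0$ on $F(u)$, and $1/\partial_nu(0)=\sqrt{1+|\nabla\varphi(0)|^2}$.

Constants $c,C$ depend only on $n,f,\lambda$, and only on $n$ in case (C). The symbol $\approx$ means comparability up to such constants. We assume that $R$ exceeds a large constant. In case (C) this costs nothing, because the dilation $u\mapsto tu(\cdot/t)$ preserves $h/r$ and $\partial_nu(0)$. Volume integrals are taken over $\Omega$.

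**Proposition 4.** *In all three cases, $\partial_nu(0)\ge e^{-C(1+h/r)}$.*

### 2.1. The weight

Write
$$
g=|\nabla u|,\qquad w=\partial_nu,\qquad \nu=\nabla u/g,\qquad \mathcal L=\Delta-f'(u).
$$
Then $g\ge w>0$ and $\mathcal Lw=0$. Define smooth functions $b,\chi$ of one variable, with $f=b\chi$, as follows.

* (A) Take $b(t)=a-t$ and $\chi=f/b$. Then $\chi(t)\approx t(1-t)$.
* (B) Take $b=f$ in a neighborhood of $[a,\infty)$, with $b'<0$ on $[0,a]$. Let $\chi=f/b$ on $[0,a]$ and $\chi=1$ on $[a,\infty)$. Then $\chi(t)\approx\min(t,1)$.
* (C) Take $b=0$ and $\chi=1$.

Fix $\kappa\in(0,1/2]$ with $8\kappa^2|\chi''|\le-b'$, taking $\kappa=1/2$ in case (C). We abbreviate $\chi(u)$ to $\chi$. Since $\chi'f-f'\chi=-b'\chi^2$,
$$
\mathcal L\chi=\chi''g^2-b'\chi^2\ge-\tfrac12b'\chi^2\ge0\qquad\text{on }\{g<2\kappa\chi\}. \tag{4}
$$
Set
$$
G=g+\max(g,\kappa\chi),\qquad v=\log(G/w)>0,\qquad d\mu=G^2\mathbf 1_\Omega\,dx .
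$$

Let $W(t)=\int_0^tf$ in cases (A) and (B), and $W=1/2$ in case (C). In every case $W\approx\chi^2$. The energy density and the last column of the stress-energy tensor are
$$
E=\tfrac12g^2+W(u),\qquad Y=Ee_n-w\nabla u .
$$
We have $E\approx G^2$, $|Y|\le CG^2$ and $\operatorname{div}Y=0$. In case (C), $Y\cdot\nu=w-w=0$ on $F(u)$. Therefore
$$
\int Y\cdot\nabla\psi\,dx=0\qquad\text{for all Lipschitz }\psi\text{ with compact support in }Q_8. \tag{5}
$$

**Lemma 5.**

1. *In $Q_4\cap\Omega$ we have $g\le C\chi$, and hence $G\approx\chi\le C$.*
2. *$\mu(Q_4\cap\{x_n\le-h-R\})\le C$.*
3. *$\mu(Q_3)\le C(1+h/R)R^d$, where $d=n-1$ in case (A) and $d=n$ otherwise.*

*Proof.* (1) In cases (A) and (B) we have $|\Delta u|\le Cu$. Harnack's inequality and gradient estimates on unit balls give $g\le Cu$ in $Q_7$. In case (A) we likewise get $g\le C(1-u)$, which proves the claim.

In cases (B) and (C) it remains to show that $g\le C$. Let $U=(u-1)^+$ in case (B) and $U=u$ in case (C), so that $U$ is harmonic where positive. Let $x\in Q_5$ with $U(x)>0$, and let $\rho=\operatorname{dist}(x,\{U=0\})$.

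If $\rho\ge R$, then $g(x)\le CU(x)/R$. Otherwise let $y\in Q_6$ be a nearest zero of $U$. Harnack's inequality and the Hopf barrier in $B_\rho(x)$ give $U(x)/\rho\le Cg(y)\le C$. Hence $g(x)\le CU(x)/\rho\le C$.

Thus $g\le C(1+u/R)$ in $Q_5\cap\Omega$. Integrating along segments from the origin gives $u\le CR$ on the top of $Q_4$. By monotonicity this holds in all of $Q_4$, so $g\le C$ there.

(2) In case (C) the set is disjoint from $\Omega$. In the other cases, let $x$ belong to it. Then $u\le a$ on $B_R(x)$. We claim that $\Delta u\ge cu$ on $B_{R/2}(x)$. This is clear in case (B).

In case (A), choose $\sigma>0$ with $f'\le-\sigma$ on $[a-\sigma,a]$. Choose $\rho_0$ so that the first Dirichlet eigenvalue of $B_{\rho_0}$ is less than $\sigma$. Since $w>0$ and $\mathcal Lw=0$, no ball of radius $\rho_0$ lies in $\{a-\sigma\le u\le a\}$. The function $a-u$ is nonnegative in $B_R(x)$ and solves $\Delta(a-u)=-\chi\,(a-u)$. Harnack's inequality therefore gives $a-u\ge c$ on $B_{R/2}(x)$, and the claim follows.

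Comparison with a multiple of $y\mapsto\sum_i\cosh(\sqrt c\,(y_i-x_i))$ now gives $u(x)\le Ce^{-cR}$. By part (1),
$$
G\le Ce^{-cR}\qquad\text{on }Q_4\cap\{x_n\le-h-R\}. \tag{6}
$$
This set has volume $CR^n$, so (2) follows.

(3) In cases (B) and (C), use $G\le C$. In case (A), we have $\int_{Q_4}w\le CR^{n-1}$ because $0<u<1$. Let $\zeta(x')$ be a cutoff supported in $B'_{4R}$, equal to $1$ on $B'_{3R}$, with $|\nabla\zeta|\le C/R$. For $-h-4R<t<4R$ put
$$
I(t)=\int(E-w^2)(x',t)\,\zeta(x')\,dx'.
$$
Since $\operatorname{div}Y=0$, we have $I'(t)=-\int w\,\nabla u\cdot\nabla\zeta\,dx'$. Hence $\int|I'|\,dt\le CR^{n-2}$. By (6), $|I(-h-2R)|\le C$. So $I(t)\le CR^{n-2}$ for all $t$, and
$$
\int_{Q_3}E\le\int I\,dt+\int_{Q_4}w^2\le C(h+R)R^{n-2}.\qquad\square
$$

### 2.2. A Caccioppoli inequality

In case (A), define $\alpha\ge0$ by
$$
\alpha^2G=g|\nabla\nu|^2+\tfrac\kappa2\chi^2\,\mathbf 1_{\{g<\kappa\chi\}}. \tag{7}
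$$
In cases (B) and (C), put $\alpha=0$.

**Lemma 6.** *For $k\ge0$ and every Lipschitz $\zeta$ with compact support in $Q_8$,*
$$
\int_{\{v>k\}}\zeta^2\big(|\nabla v|^2+\alpha^2\big)\,d\mu\le4\int_{\{v>k\}}|\nabla\zeta|^2\,d\mu .
$$

*Proof.* Since $\mathcal L\nabla u=0$, we have $\mathcal Lg=g|\nabla\nu|^2$. This is the identity underlying the Sternberg–Zumbrun inequality [SZ].

On $\{g>\kappa\chi\}$, the function $\max(g,\kappa\chi)$ equals $g$. On $\{g<2\kappa\chi\}$ it is a maximum of two subsolutions of $\mathcal L$, by (4). These open sets cover $\Omega$, so $\mathcal L\max(g,\kappa\chi)$ is a nonnegative measure. On the open set $\{g<\kappa\chi\}$ this measure equals $\kappa\mathcal L\chi$. Hence $\mathcal LG\ge\alpha^2G$.

The function $G$ is locally Lipschitz and $\mathcal Lw=0$. Therefore, in distributions on $\Omega$,
$$
\operatorname{div}(G^2\nabla v)=\operatorname{div}\Big(G\nabla G-\frac{G^2}w\nabla w\Big)=G^2|\nabla v|^2+G\,\mathcal LG\ge G^2\big(|\nabla v|^2+\alpha^2\big).
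$$

In case (C), $G=2g$ near $F(u)$, so $v$ is smooth up to $F(u)$. Since $g=1$ on $F(u)$, the vector $\nabla g=D^2u\,\nu$ is normal there. That is, $D^2u\,\nu=u_{\nu\nu}\nu$. Hence $\partial_\nu g=u_{\nu\nu}$ and $\partial_\nu w=u_{\nu\nu}w$, and so $\partial_\nu v=0$ on $F(u)$.

In all cases, then, every Lipschitz $\psi\ge0$ with compact support in $Q_8$ satisfies
$$
\int\psi\big(|\nabla v|^2+\alpha^2\big)\,d\mu\le-\int\nabla v\cdot\nabla\psi\,d\mu .
$$
Take $\psi=\zeta^2\min\{(v-k)^+/s,1\}$. Differentiating the second factor produces a nonpositive term, which we discard. Let $s\downarrow0$ and apply Cauchy–Schwarz. $\square$

### 2.3. The steep set has small measure

**Lemma 7.** *For $K\ge1$,*
$$
\mu(\{v>K\}\cap B_R)\le \frac{C(1+h/R)}{K}\,R^d+C .
$$

*Proof.* Let $\zeta(x')$ be a cutoff supported in $B'_{2R}$, equal to $1$ on $B'_R$, with $|\nabla\zeta|\le C/R$. Let $\theta(x_n)$ be the continuous function that vanishes outside $[-h-2R,R]$, equals $2R$ on $[-h-R,-R]$, and is linear on the two remaining intervals. Put $v_K=\min(v,K)$.

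We have $\theta'=-1$ on $(-R,R)$ and $\theta'=2$ on $(-h-2R,-h-R)$. So (5) with $\psi=\theta\zeta v_K$ gives
$$
\begin{aligned}
\int_{\{|x_n|<R\}}\zeta v_KE={}&\int_{\{|x_n|<R\}}\zeta v_Kw^2-\int\theta v_Kw\,\nabla u\cdot\nabla\zeta\\
&+\int\theta\zeta\,Y\cdot\nabla v_K+2\int_{\{-h-2R<x_n<-h-R\}}\zeta v_KY_n .
\end{aligned}
$$
Since $\log t\le t$, we have $vw\le G$. The first two terms on the right are therefore at most $C\mu(Q_3)$.

For the third term, apply Lemma 6 with $k=0$ and a cutoff between $Q_2$ and $Q_3$. This bounds the term by
$$
CR\int_{Q_2}|\nabla v|\,d\mu\le CR\,\mu(Q_3)^{1/2}\big(R^{-2}\mu(Q_3)\big)^{1/2}=C\mu(Q_3).
$$
The last term is at most $CK$, by Lemma 5(2). The left side is at least $cK\mu(\{v>K\}\cap B_R)$. Now use Lemma 5(3). $\square$

### 2.4. A Sobolev-type inequality

**Lemma 8.** *Let $0\le\eta\le1$ be Lipschitz with compact support in $Q_4$, and put*
$$
M=\int\eta\,d\mu,\qquad D=\int(|\nabla\eta|+\alpha\eta)\,d\mu .
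$$
*Then $\int\eta^2\,d\mu\le C(1+M^{1/d})D$.*

*Proof.* **Case (C).** Here $G\approx1$, and the divergence theorem gives
$$
\int_{F(u)}\eta\,d\mathcal H^{n-1}=-\int\nabla u\cdot\nabla\eta\le CD .
$$
So $\eta\mathbf 1_\Omega$ has total variation at most $CD$. By the Hölder and Sobolev inequalities,
$$
\int\eta^2\le\|\eta\mathbf 1_\Omega\|_{n/(n-1)}\,\|\eta\mathbf 1_\Omega\|_n\le CDM^{1/n}.
$$

**Case (B).** The field $X=\min(u,1)\nabla u$ satisfies $|X|\le C\chi^2$ and
$$
\operatorname{div}X\ge\min(u,1)f(u)\ge c\chi^2\mathbf 1_{\{u<a\}}.
$$
Testing with $\eta$ gives $\int_{\{u<a\}}\eta\,d\mu\le CD$. Since $|\nabla\chi^2|\le C\chi^2\mathbf 1_{\{u<a\}}$, it follows that $\int|\nabla(\chi^2\eta)|\le CD$. As $\chi=1$ on $\{u\ge a\}$,
$$
\int_{\{u\ge a\}}\eta^2\,d\mu\le C\|\chi^2\eta\|_{n/(n-1)}\,\|\chi^2\eta\|_n\le CDM^{1/n}.
$$
Adding the two estimates proves the claim.

**Case (A).** We may assume $0<D<M$, since otherwise the claim is trivial. Fix $\tau>0$ such that $f'>0$ on $[0,\tau]\cup[1-\tau,1]$, and let $N=\{\tau\le u\le1-\tau\}$. Then $|f(u)\nabla u|\le C\chi^2$ and
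$$
\operatorname{div}(f(u)\nabla u)=f(u)^2+f'(u)g^2\ge c\chi^2-C\mathbf 1_N .
$$
Testing with $\eta^2$ gives $\int\eta^2d\mu\le C\int_N\eta^2dx+CD$.

On $N$ we have $G\approx\chi\approx1$. By (7), $\alpha\ge c$ on $N\cap\{g<\kappa\chi\}$. So, with $N^*=N\cap\{g\ge\kappa\chi\}$,
$$
\int\eta^2\,d\mu\le C\int_{N^*}\eta^2\,dx+CD. \tag{8}
$$

Let $s=D/M$, and consider the positive semidefinite field
$$
S=\eta\,\big(g^2I-\nabla u\otimes\nabla u+s\chi^2I\big).
$$
On $N^*$ we have $\det S=\eta^n(g^2+s\chi^2)^{n-1}s\chi^2\ge cs\eta^n$. Moreover,
$$
\operatorname{div}(g^2I-\nabla u\otimes\nabla u)=D^2u\,\nabla u-\Delta u\,\nabla u=g^2\big((\nu\cdot\nabla)\nu-(\operatorname{div}\nu)\nu\big).
$$
By (7), this has norm at most $Cg^2|\nabla\nu|\le CG^2\alpha$. Also $|\nabla\chi^2|\le CG^2$. Hence $\int|\operatorname{div}S|\le C(D+sM)=2CD$.

Since $\eta^2\le\eta^{n/(n-1)}$, Serre's inequality (3) yields
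$$
\int_{N^*}\eta^2\,dx\le Cs^{-\frac1{n-1}}D^{\frac n{n-1}}=CDM^{\frac1{n-1}} .
$$
Together with (8), this proves the lemma. $\square$

### 2.5. Proof of Proposition 4 and Theorem 3

There are constants $\rho_1\in(0,1]$, $c_1>0$ and $C_1$ such that
$$
\mu(B_{\rho_1})\ge c_1,\qquad v\ge\log\frac1{w(0)}-C_1\quad\text{on }\Omega\cap B_{\rho_1}. \tag{9}
$$
In cases (A) and (B), the facts $u(0)=\lambda$ and $g\le C$ give $G\ge c$ on a small ball $B_{\rho_1}$. Harnack's inequality for $\mathcal Lw=0$ gives $w\le Cw(0)$ there. In case (C) we have $G\ge1/2$. After a sufficiently large dilation we also have $|\Omega\cap B_1|\ge|B_1|/3$ and $w\le2w(0)$ on $\Omega\cap B_1$. This dilation affects none of the constants above.

For $K\ge1$, put
$$
k_j=K+1-2^{-j},\qquad r_j=\tfrac R2(1+2^{-j}),\qquad m_j=\mu(\{v>k_j\}\cap B_{r_j}).
$$
Let $\zeta_j$ be a cutoff supported in $B_{r_j}$, equal to $1$ on $B_{r_{j+1}}$, with $|\nabla\zeta_j|\le C2^j/R$. Apply Lemma 8 to
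$$
\eta=\zeta_j\min\{2^{j+1}(v-k_j)^+,1\}.
$$
Clearly $M\le m_j$ and $\int\eta^2d\mu\ge m_{j+1}$. By Lemma 6 and Cauchy–Schwarz, $D\le C4^jm_j/R$. Therefore
$$
m_{j+1}\le C4^jR^{-1}\big(1+m_j^{1/d}\big)m_j .
$$

Suppose that $\log(1/w(0))>K+1+C_1$. By (9), $m_j\ge c_1$ for all $j$, so $1+m_j^{1/d}\le Cm_j^{1/d}$. The numbers $y_j=m_j/R^d$ then satisfy
$$
y_{j+1}\le C_24^jy_j^{1+1/d}.
$$
If $y_0\le C_2^{-d}4^{-d^2}$, induction gives $y_j\le4^{-dj}y_0\to0$. This contradicts $m_j\ge c_1$.

By Lemma 7, $y_0\le C(1+h/R)/K+CR^{-d}$. So the smallness condition on $y_0$ holds when $R$ exceeds a constant and $K=C_3(1+h/R)$ with $C_3$ large. For this $K$ we conclude that $\log(1/w(0))\le K+1+C_1$.

This proves Proposition 4. Theorem 3 follows, since $g(0)\le C$. $\square$

## 3. Proof of Theorem 1

We use two published results.

**(I)** [AC, §4, in particular 4.3–4.9]. Let $u\ge0$ be continuous and harmonic where positive. Suppose that its averages over small spheres centered on $F(u)$ are comparable to the radius, locally uniformly. Then $\{u>0\}$ has locally finite perimeter. At $\mathcal H^{n-1}$-almost every point $x_0$ of its reduced boundary,
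$$
u(x_0+x)=q\,(x\cdot\nu)^++o(|x|),
$$
where $q>0$ and $\nu$ is the inner normal.

**(II)** [ESV, Theorem 1.1]. If $u\le\tilde u$ are minimizers of $J$ in an open set and their free boundaries have no common regular point, then their free boundaries are disjoint.

Let $u$ satisfy (1). The slabs $\{x_n<-L+\delta\}$ and $\{x_n>L-\delta\}$ are connected and do not meet $F(u)$. Since $u$ is monotone and $F(u)\neq\emptyset$, it vanishes on the first slab and is positive on the second. Extend $u$ by zero downwards.

The positive set is $\Omega=\{x_n>\varphi(x')\}$, where $\varphi(x')=\max\{t:u(x',t)=0\}$. It is connected, so the strong maximum principle gives $w=\partial_nu>0$ in $\Omega$. Like every viscosity solution, $u$ is subharmonic and locally Lipschitz [CS, Lemma 11.19].

**Step 1: nondegeneracy.** We use the sliding barrier of [DJ]. Let $x_0\in F(u)$ and let $\rho$ be small. Let $\Phi$ be the continuous radial function on $\overline B_\rho(x_0)$ that vanishes on $B:=\overline B_{\rho/2}(x_0)$, is harmonic outside $B$, and has slope $1/2$ on $\partial B$. It equals $c_n\rho$ on $\partial B_\rho(x_0)$.

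Suppose that $u<c_n\rho$ on $\partial B_\rho(x_0)$. Let $s\ge0$ be the least number for which $u_s=u(\cdot-se_n)$ vanishes on $B$. Since $u_s\le u$, the maximum principle gives $u_s\le\Phi$. By the viscosity condition, $F(u_s)$ does not meet $\partial B$. So $u_s$ vanishes in a neighborhood of $B$. If $s>0$, this contradicts the choice of $s$. If $s=0$, it contradicts $x_0\in F(u)$.

Thus $\max_{\partial B_\rho(x_0)}u\ge c_n\rho$. Together with the Lipschitz bound, this verifies the hypothesis of (I).

**Step 2: the free boundary condition on almost every vertical line.** At a point as in (I), the rescalings $u(x_0+\rho x)/\rho$ converge locally uniformly to $q(x\cdot\nu)^+$. By Step 1, their free boundaries converge locally to $\nu^\perp$. By the standard stability of viscosity solutions under such limits, $q(x\cdot\nu)^+$ is a viscosity solution. Hence $q=1$.

Vol'pert's slicing theorem [CCF, Theorem G] says that, on almost every vertical line, the essential boundary of the slice of $\Omega$ is the slice of the reduced boundary, and $\nu_n\ne0$ there. So, for almost every $x'$, the expansion in (I) holds at $(x',\varphi(x'))$ with $q=1$. Monotonicity gives $\nu_n>0$. The upward vertical ray is then nontangential, and interior estimates for harmonic functions give
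$$
\lim_{t\downarrow0}|\nabla u(x',\varphi(x')+t)|=1\qquad\text{for a.e. }x'. \tag{10}
$$

**Step 3: a calibration.** The next lemma adapts the calibration by translates of Alberti, Ambrosio and Cabré [AAC].

**Lemma 9.** *Let $T\in(L-\delta,L)$, and let $V\subset\{x_n<T\}$ be open and compactly contained in the cylinder. If $m-u\in H^1_0(V)$ and $0\le m(x)\le u(x',T)$ in $V$, then $J_V(u)\le J_V(m)$.*

*Proof.* For $0<t\le u(x',T)$, define $p(x',t)=\nabla u(x',y)$, where $y$ is determined by $u(x',y)=t$. Since $w>0$, the field $p=(p',p_n)$ is smooth. It satisfies
$$
\operatorname{div}_{x'}p'+\tfrac12\partial_t|p|^2=\Delta'u-\frac{\nabla'w\cdot\nabla'u}{w}+\frac{\nabla u\cdot\nabla w}w=\Delta u=0 .
$$
For small $\tau>0$, let $m_\tau=\max(m,\tau)$ and $X_m(x)=2\int_\tau^{m_\tau(x)}p(x',t)\,dt$. Then
$$
\begin{aligned}
\operatorname{div}X_m&=2p(x',m_\tau)\cdot\nabla m_\tau-|p(x',m_\tau)|^2+|p(x',\tau)|^2\\
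&\le\big(|\nabla m|^2+|p(x',\tau)|^2\big)\mathbf 1_{\{m>\tau\}},
\end{aligned}
$$
with equality for $m=u$. Since $X_m-X_u\in H^1_0(V;\mathbb R^n)$,
$$
\int_{V\cap\{u>\tau\}}\big(|\nabla u|^2+|p(x',\tau)|^2\big)\le\int_{V\cap\{m>\tau\}}\big(|\nabla m|^2+|p(x',\tau)|^2\big).
$$
By (10) and the Lipschitz bound, $|p(x',\tau)|\to1$ boundedly and almost everywhere as $\tau\downarrow0$. Passing to the limit proves the lemma. $\square$

Fix such a $T$. If $V$ is a small ball centered on $F(u)$, then $\max_{\overline V}u<u(x',T)$ for all $x\in V$. Truncating a competitor to the range $[0,\max_{\overline V}u]$ does not increase its energy. So Lemma 9 shows that $u$ minimizes $J$ in $V$.

**Step 4: conclusion.** Suppose that $x_0$ and $x_0+se_n$ both lie in $F(u)$, with $s>0$. Then $u\le\tilde u:=u(\cdot+se_n)$ are minimizers near $x_0$, and $\tilde u-u$ is positive and harmonic in $\{u>0\}$. At a common regular free boundary point, Hopf's lemma would give $|\nabla\tilde u|>|\nabla u|=1$, which is impossible. By (II), the two free boundaries are disjoint near $x_0$. This is a contradiction.

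Hence $F(u)$ is exactly the graph of $\varphi$. This function is bounded and has closed graph, so it is continuous. Each free boundary point therefore lies in a small cylinder in which $u$ minimizes $J$ and $F(u)$ stays away from the top and bottom. By [DJ, Theorem 1.1], stated in the introduction, $\varphi$ is smooth.

Finally, translate $(x',\varphi(x'))$ to the origin. Proposition 4 in case (C), with $h=\varphi(x')-\inf_{B'_r(x')}\varphi$, gives (2). The last assertion of the theorem follows by taking $r=\delta$. $\square$

## 4. Proof of Theorem 2

**The solution.** Fix a small absolute constant $\beta>0$. For $T\ge2$, put $\gamma=\beta/\cosh T$. On the rectangle $P=\{\xi\in\mathbb C:|\operatorname{Re}\xi|<T+1,\ |\operatorname{Im}\xi|<1\}$, define
$$
\Theta(\xi)=\gamma\cosh\xi,\qquad Z(\xi)=i\int_0^\xi e^{-i\Theta(\sigma)}\,d\sigma .
$$
On $P$ we have $\operatorname{Re}\Theta>0$ and $|\Theta|\le\gamma\cosh(\operatorname{Re}\xi)\le3\beta$. Thus $|Z'-i|\le C\beta$, and $Z$ is injective on the convex set $P$.

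Integrating first horizontally and then vertically gives $|Z(\xi)-i\xi|\le C\beta$, uniformly in $T$. By Rouché's theorem, the inverse $\xi(z)$ is defined for $z=x+iy$ with $|x|<1/2$ and $|y|<T+1/2$. It satisfies $\xi(z)=-iz+O(\beta)$.

Set $u=(\operatorname{Im}\xi(z))^+$. We have $\xi'(z)=-ie^{i\Theta}$, and $\Theta$ is real when $\xi$ is real. So $|\nabla u|=1$ on $F(u)$, and $u$ is a classical one-phase solution. Moreover,
$$
\partial_y\operatorname{Im}\xi=e^{-\operatorname{Im}\Theta}\sin(\operatorname{Re}\Theta)>0,\qquad \partial_y^2\operatorname{Im}\xi=\operatorname{Re}\big(\gamma e^{2i\Theta}\sinh\xi\big). \tag{11}
$$

**The free boundary.** It is the curve
$$
s\mapsto\Big(\int_0^s\sin\Theta,\ \int_0^s\cos\Theta\Big),
$$
whose two coordinates are odd and increasing in $s$. At $s=T-1$, the first coordinate is at least
$$
\frac\gamma2\sinh(T-1)\ge\frac{\beta\sinh1}{2\cosh2}>\frac\beta8 .
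$$
Put $c=\beta/16$. Over $|x|<2c$, the free boundary is therefore a graph $y=\varphi(x)$ with
$$
|\varphi|\le T-1,\qquad \varphi'(0)=\cot\gamma\ge\frac1{2\gamma}\ge e^T .
$$
From now on, regard $u$ as a function on $\mathbb R^n$ depending only on $(x_1,x_n)=(x,y)$.

**Minimality.** Let $V=B'_c\times(-T,T)$ and $\bar u=u(x_1,T)>0$. On the top of $V$ we have $\xi=T+O(\beta)$, so $e^{2i\Theta}\sinh\xi$ has argument $O(\beta)$. By (11), $u_{yy}>0$ there. Since $u_{xx}=-u_{yy}$, the function $\bar u$ is superharmonic in $V$. Also $\bar u\ge u$ in $V$.

Let $m\ge0$ with $m-u\in H^1_0(V)$. Then $(m-\bar u)^+\in H^1_0(V)$, so
$$
\int_{\{m>\bar u\}}\big(|\nabla m|^2-|\nabla\bar u|^2\big)\ge2\int_V\nabla\bar u\cdot\nabla(m-\bar u)^+\ge0 .
$$
Hence $J_V(m)\ge J_V(\min(m,\bar u))$. Lemma 9, applied after a dilation in $B'_{2c}\times(-T-\frac12,T+\frac12)$, gives $J_V(\min(m,\bar u))\ge J_V(u)$. Thus $u$ minimizes $J$ in $V$.

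Given $L\ge2/c$, take $T=cL$. The function $u(c\,\cdot)/c$ minimizes $J$ in $B'_1\times(-L,L)$ and satisfies (1) with $\delta=1$. Its free boundary has slope at least $e^{cL}$ at the origin. $\square$
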